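\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\vf}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\defn}[1]{\medskip\noindent{\sc #1:}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\NUH}{NUH}

\title[Closed orbits of almost every flow]{Counting all the closed orbits of almost every three dimensional flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the prime orbit theorem for almost every real-analytic or Gevrey flow with positive speed and
positive topological entropy $h$ on a closed three dimensional manifold. All closed orbits are counted, and
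no hyperbolicity is assumed. In particular, almost every analytic metric on a closed surface of negative
Euler characteristic has $(k+o(1))e^{hT}/hT$ closed geodesics of length at most $T$, whatever its
curvature. Here $k$ is the number of ergodic measures of maximal entropy.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the asymptotic number of closed orbits of a typical flow in dimension three.

Let $\pi(T)$ be the number of simple closed orbits of period at most $T$, and let $h$ be the topological
entropy. For weak mixing Anosov and Axiom A flows, $\pi(T)\sim e^{hT}/hT$ \cite{Ma,PP}. Lima and Sarig,
sharpening a theorem of Katok \cite{Kat}, proved that $\pi(T)\geq Ce^{hT}/T$ for every three dimensional
$C^\infty$ flow with positive speed and $h>0$ \cite{LS}. They observed that their method gives no upper
bound. None is valid in general: periodic orbits can grow arbitrarily fast, even in the analytic category
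\cite{Ka,As}. The upper bounds in the literature are of three kinds.
\begin{enumerate}[(1)]
\item {\em Orbits with prescribed hyperbolicity.} For $C^\infty$ surface diffeomorphisms, Burguet found the
growth rate of the saddles whose exponents are bounded away from zero \cite{Bu20}. Liao and Tong found their
exact asymptotics \cite{LT1,LT2}, and announced a version for flows.
\item {\em Homotopy classes.} Margulis's formula holds for free homotopy classes on rank one manifolds of
nonpositive curvature \cite{Ri}, and on higher genus surfaces without conjugate points \cite{CKW}.
\item {\em All orbits, for many systems.} Growth is at most exponential for a dense set of maps \cite{AM}
and of vector fields \cite{VF}. For almost every diffeomorphism, in the sense of prevalence, Kaloshin and
Hunt proved the bound $\exp(Cn^{1+\delta})$ \cite{KH}. The meaning of ``almost every'' matters: for
Baire generic families, Arnold's conjecture of exponential growth is false \cite{As,Be}.
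\end{enumerate}
We obtain the exact asymptotics for all closed orbits, for almost every flow.

Here is the simplest case. Embed a closed real-analytic surface $S$ analytically in a torus
$\T^D=(\R/2\pi\Z)^D$, and let $e_\xi(x):=\cos\langle\xi,x\rangle+\sin\langle\xi,x\rangle$ for $\xi\in\Z^D$.
Given a metric $g$ and numbers $a>0$, $s\geq1$, let
\begin{equation}\label{famG}
g_\omega:=\exp\Bigl(2a\sum_{\xi}\omega_\xi\, e^{-|\xi|^{1/s}}e_\xi\Bigr)\,g,
\end{equation}
where the $\omega_\xi$ are independent and uniformly distributed in $[-1,1]$. If $s=1$ and $g$ is analytic,
then $g_\omega$ is analytic.

\begin{thm}\label{ThmSurface}
Suppose $g$ is analytic, $s=1$, and $S$ is connected with negative Euler characteristic. For almost every
$\omega$, the number of oriented prime closed geodesics of $g_\omega$ of length at most $T$ is asymptotic to
$k\,e^{hT}/hT$. Here $h>0$ is the topological entropy of the geodesic flow of $g_\omega$, and $k<\infty$ is
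the number of its ergodic measures of maximal entropy.
\end{thm}

The metric may have conjugate points and infinitely many elliptic closed geodesics. The Euler characteristic
is only used to ensure that $h>0$, and the formula also holds on the other closed surfaces, almost surely on
the event $h>0$.

We turn to the general statement. A map has {\em Gevrey class $s$} if, locally in analytic charts, its
derivatives of order $m$ are bounded by $C^{m+1}m!^s$. Class $1$ means analytic.

\defn{Random vector fields} Let $M\subset\T^D$ be a closed analytic three dimensional manifold, and let
$V_1,\dots,V_D$ be the orthogonal projections to $TM$ of the coordinate fields. Given a vector field $X$ of
class $s$, let
\begin{equation}\label{famV}
X_\omega:=X+a\sum_{\xi,j}\omega_{\xi j}\,e^{-|\xi|^{1/s}}e_\xi V_j ,
\end{equation}
with $\omega_{\xi j}$ independent and uniform in $[-1,1]$. The law of $X_\omega-X$ does not depend on $X$.
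So a property which holds almost surely for every $X$ is prevalent in the sense of \cite{HSY}.

\defn{The prime orbit theorem} Write $\ell(\gamma)$ for the period of a simple closed orbit $\gamma$. A flow
with $h>0$ {\em satisfies the prime orbit theorem} if it has finitely many ergodic measures of maximal entropy
$\mu_1,\dots,\mu_k$, and:
\begin{enumerate}[(P1)]
\item $\pi(T)\sim k\,e^{hT}/hT$.
\item $he^{-hT}\sum_{\ell(\gamma)\leq T}\int_\gamma F\,dt\to\sum_i\int F\,d\mu_i$ for every continuous $F$.
\item The closed orbits which are not saddles with both exponents of modulus at least $h/48$ have upper
exponential growth rate strictly less than $h$.
\end{enumerate}

\begin{thm}\label{ThmMain}
Suppose $X$ and $g$ have Gevrey class $s\geq1$. Let $\vf$ be the flow of $X_\omega$, or the geodesic flow of
$g_\omega$. For almost every $\omega$ such that $\vf$ has positive speed, either $h=0$ and
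$\pi(T)\leq e^{o(T)}$, or $h>0$ and $\vf$ satisfies the prime orbit theorem.
\end{thm}

After an additional random time change, $k=1$ almost surely (Corollary \ref{CorOne}). Margulis's formula
$\pi(T)\sim e^{hT}/hT$ then holds with no change at all.

Theorem \ref{ThmMain} is deduced from a deterministic criterion. Let $P_\gamma$ denote the linearized
Poincar\'e map of $\gamma$.

\defn{Condition (D)} For all large $T$, every simple closed orbit of period at most $T$ satisfies
$|\det(I-P_\gamma)|\geq\exp(-\exp T^{3/4})$.

\defn{Condition (I)} No infinite set of closed orbits has pairwise commensurable periods.

\begin{thm}\label{ThmCriterion}
Let $\vf$ be a Gevrey flow with positive speed on a closed three dimensional manifold, which satisfies
{\rm(D)} and {\rm(I)}. If $h=0$ then $\pi(T)\leq e^{o(T)}$. If $h>0$ then $\vf$ satisfies the prime orbit
theorem.
\end{thm}

Part 1 shows that (D) and (I) hold almost surely. We perturb by interpolation and treat nearly multiple
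orbits separately, as Kaloshin and Hunt do \cite{KH}. Since (D) allows doubly exponential degeneracy, crude
estimates are enough.

Part 2 shows that (D) forces most closed orbits to lie mostly in fixed Pesin blocks. We first bound the
number of closed orbits in a small Bowen ball using B\'ezout's theorem, an idea which goes back to
\cite{AM,Y85}. We then show that a stretch of orbit with no new expansion produces little entropy. This is a
form of the neutral block principle of Buzzi, Crovisier and Sarig \cite{BCS22}, which Liao and Tong applied to
saddles \cite{LT2}. Our version uses three dimensional charts rather than unstable curves, so it applies to
orbits which are not known to be hyperbolic. The passage from there to Pesin blocks follows \cite{BCS25}.

Part 3 counts the remaining orbits with the Markov partition of \cite{LS}. That coding is only finite-to-one,
so we must show that its multiplicity does not affect the constant. For diffeomorphisms this is done with
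Buzzi's injective codings \cite{Bz,LT1}. We use instead a fibre product built from the Bowen relation
\cite{BB}. The finiteness of $k$, known from \cite{Za} (see also \cite{BCLLY,LL}), comes out of the count.

We do not prove Theorem \ref{ThmMain} for a prevalent set in the space of all $C^\infty$ vector fields, and
we obtain no error term in (P1).

\subsection*{Standing assumptions}
$M\subset\T^D$ is a closed analytic three dimensional manifold, and $\vf$ is generated by a vector field of
class $s$ with no zeroes. For a geodesic flow, $M$ is the bundle of oriented directions of $S$. The letter
$C$ denotes constants which do not depend on $T$, and whose value may change from line to line.

We let $s':=1.01s$, so that cut-off functions of class $s'$ exist. For a large fixed $R$, let
$\|F\|_G:=\sum_m\sup\|D^mF\|/(R^m m!^{s'})$, computed in a fixed finite atlas. Gevrey classes are closed under
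inverse functions and under solving differential equations, with uniform bounds \cite{Ko}. So flow boxes,
Fermi coordinates, and holonomies over bounded times obey uniform Gevrey bounds. We also use three facts
which are proved in the appendix.
\begin{enumerate}[(G1)]
\item $\|F_1F_2\|_G\leq\|F_1\|_G\|F_2\|_G$.
\item A composition of $n$ maps with uniform Gevrey bounds has $m$-th derivative at most $C^{nm}m!^{s'}$,
for all $m,n\geq1$.
\item A function $F$ on $M$ or $S$ equals $\sum y_\xi e_\xi$ with
$|y_\xi|\leq C\|F\|_G\exp(-|\xi|^{1/s'}/C)$.
\end{enumerate}

\part{Typical flows}

\section{Nondegeneracy of closed orbits}

\begin{thm}\label{ThmTypical}
In the families \eqref{famG} and \eqref{famV}, almost every flow with positive speed satisfies {\rm(D)} and
{\rm(I)}.
\end{thm}

Theorems \ref{ThmCriterion} and \ref{ThmTypical} imply Theorem \ref{ThmMain}, and hence Theorem
\ref{ThmSurface}.

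The parameters with positive speed are covered by countably many boxes, on each of which the generator stays
close to one vector field without zeroes. We work in one such box. Fix finitely many analytic discs
$\{z\in\R^2:|z|\leq3\}\hookrightarrow M$ and $t_0>0$ so that the following holds for all $\omega$ in the box.
The discs are uniformly transverse to the flow, $(t,z)\mapsto\vf^t(z)$ is an embedding on each disc for
$|t|\leq2t_0$, and every orbit meets the {\em core} $\{|z|\leq1\}$ of some disc.

\defn{Loops} A {\em loop} is an orbit segment of duration $0<\tau\leq T+1$ from a point $z$ of a disc, with
$|z|\leq2$, to the same disc. We write $F$ for the germ of its holonomy, and $P:=DF(z)$. Its {\em gap} is
$|F(z)-z|$. It is {\em $\delta$--simple} if it does not meet the disc within distance $\delta$ of $z$ at any
time in $(0,\tau)$.

\medskip
Let $J:=\lceil4\log T\rceil$, $H_{J+1}:=T^{100}$ and $H_j:=H_{j+1}^{1.2}$. Since $4\log1.2<0.73$, we have
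$H_0\leq\exp T^{0.74}$ for large $T$. Let $\Theta_\alpha(P):=(1+\det P)\cos\alpha-\tr P$. This is the real
part of $e^{-i\alpha}\det(e^{i\alpha}I-P)$.

\subsection*{Reduction to simple loops}

\begin{lem}\label{LemDescent}
Let $T$ be large, and suppose $\ell(\gamma)\leq T$ and $|\det(I-P_\gamma)|\leq e^{-H_0}$. Then there are
$H\in\{H_1,\dots,H_{J+1}\}$, a rational $\alpha/2\pi$ with denominator at most $T^2$, and an
$e^{-H}$--simple loop starting in a core, such that
\begin{equation}\label{resonant}
\text{\rm gap}\leq\exp(-H^{1.2}),\qquad|\Theta_\alpha(P)|\leq\exp(-H^{1.15}).
\end{equation}
\end{lem}

\begin{proof}
Take $z\in\gamma$ in a core, and let $\eta_j:=e^{-H_j}$. Let $\tau_j$ be the first positive time at which
the orbit of $z$ meets the disc within distance $\eta_j$ of $z$. Then
$T\geq\tau_0\geq\tau_1\geq\dots\geq\tau_{J+1}\geq2t_0$.

Suppose this sequence is strictly decreasing. The points $\vf^{\tau_j}z$ and $\vf^{\tau_{j+1}}z$ are
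$C\eta_{j+1}$--close. Flowing backwards for time $\tau_{j+1}$, we find a return within
$e^{CT}\eta_{j+1}\leq\eta_{j+2}$ of $z$ at time $\tau_j-\tau_{j+1}+o(1)$. So
$\tau_j\geq\tau_{j+1}+\tau_{j+2}-o(1)\geq1.9\,\tau_{j+2}$, and $T\geq t_0\,1.9^{J/2-1}$. This is false for
large $T$.

Thus $\tau_j=\tau_{j+1}$ for some $j\leq J$. The loop of this duration has gap at most $\eta_j$ and is
$\eta_{j+1}$--simple. Let $H:=H_{j+1}$. Up to time $T$, the points $F^i(z)$ stay within $e^{CT}\eta_j$ of
$z$, and the segments between them stay within $e^{CT}\eta_j$ of the loop. Since the loop is
$\eta_{j+1}$--simple, these segments do not pass through $z$ at interior times. Therefore $\gamma$ is the
union of $m\leq CT$ of them, and $\|P_\gamma-P^m\|\leq e^{CT}\eta_j$. It follows that
\[
\prod_{\zeta^m=1}|\det(\zeta I-P)|=|\det(I-P^m)|\leq e^{CT}\eta_j .
\]
Some factor is at most $(e^{CT}\eta_j)^{1/m}\leq\exp(-H^{1.15})$, because $T\leq H^{0.01}$.
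\end{proof}

\subsection*{Perturbing a simple loop}
A {\em perturbation} is a vector field $Y$ added to $X_\omega$, or a function $u$ in the conformal factor
of $g_\omega$. Let $\delta F$ and $\delta P$ be the first order variations of $F(z)$ and $P$ which it causes,
the point $z$ being fixed. Let $E_{12},E_{21}$ be the off-diagonal elementary matrices.

\begin{lem}\label{LemControl}
Let $H\geq T^{100}$ with $T$ large. Consider a $\frac12e^{-H}$--simple loop with gap at most $e^{-H}$. Each
of the following is achieved by a perturbation with $\|\cdot\|_G\leq e^{CTH}$:
\begin{enumerate}[$(1)$]
\item $\delta F$ is a given unit vector.
\item $\delta F=0$ and $\delta P=PZ$, for $Z=E_{12}$ or $Z=E_{21}$.
\end{enumerate}
\end{lem}

\begin{proof}
{\sc Vector fields.} Use the flow box coordinates $(t,w)$ of the disc. Let $z_1,\dots,z_n$, $n\leq CT$, be
the points where the loop meets the disc at interior times, and let
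$\Pi(w):=\prod_i|w-z_i|^2/|z-z_i|^2$. Take
\[
Y:=\chi_1(t)\chi_2(w)\Pi(w)\,W(w)\cdot\partial_w .
\]
Here $\chi_1$ is supported in $(0,t_0)$ and has integral $1$, while $\chi_2$ is supported in $|w|<3$ and
equals $1$ on $|w|\leq2.5$. The field $Y$ and its derivative vanish on the strands through the $z_i$. So to
first order, the $1$--jet of $F$ at $z$ changes to that of $F\circ(\mathrm{id}+\e\Pi W)$. A constant $W$
gives (1), and $W(w)=Z(w-z)$ gives (2). The norm bound follows from (G1).

\medskip\noindent
{\sc Metrics.} Let $c:[0,\tau]\to S$ be the geodesic. Fix a small $t_1>0$, and let $B$ be the ball of radius
$t_1$ about $c(2t_1)$. The endpoints of $c$ lie outside $\overline B$. The geodesic crosses $B$ in the chord
$c(t_1,3t_1)$, and then in $n\leq CT$ further chords. Let $F_i$ be the signed distance to the geodesic which
contains the $i$-th further chord. Put $y_i(t):=F_i(c(t))$ for $t\in I:=[1.5t_1,2.5t_1]$.

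We claim that $|y_i|+|y_i'|\geq e^{-2H}$ on $I$. Otherwise $\dot c(t')$ is $Ce^{-2H}$--close to
$\pm\dot c(t)$ for some $t\in I$ and $t'\in(3t_1,\tau)$. With the plus sign, flowing back for time $t$
contradicts the simplicity of the loop. With the minus sign, $\dot c(t'-b)$ stays $e^{CT-2H}$--close to
$-\dot c(t+b)$ for $0\leq b\leq(t'-t)/2$. This is absurd when $b=(t'-t)/2$.

The Hessian of $F_i$ is $O(|F_i|)$, so $|y_i''|\leq C|y_i|$. As $t_1$ is small, the claim implies that
$\{|y_i|\leq e^{-3H}\}$ is empty or is an interval of length at most $Ce^{-H}$. Hence all $|y_i|$ exceed
$e^{-3H}$ on some interval $I'\subset I$ of length at least $1/CT$. Let $w:=\chi\prod_iF_i^4$, where
$\chi\geq0$ is supported in $B$ and equals $1$ on $c(I)$. Then $\|w\|_G\leq e^{CT}$, and
$w\circ c\geq e^{-CTH}$ on $I'$.

Let $(t,y)$ be Fermi coordinates along the first chord, and take $u=wq(t)y$ or $u=\frac12wq(t)y^2$. Neither
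affects the other chords or their Jacobi equations. Let $K$ be the curvature. In the first case, the normal
displacement of the geodesic solves $y''+Ky=wq$. In the second case $c$ remains a geodesic, and its Jacobi
equation becomes $y''+(K-\e wq)y=0$. Let $\mathcal J(t)$ be the fundamental matrix of the Jacobi equation,
with first row $(J_1,J_2)$. By variation of constants, the first order changes of the endpoint and of
$\mathcal J(\tau)$ are, respectively,
\[
\mathcal J(\tau)\int wq\begin{pmatrix}-J_2\\J_1\end{pmatrix}dt,\qquad
\mathcal J(\tau)\int wq\begin{pmatrix}-J_1J_2&-J_2^2\\J_1^2&J_1J_2\end{pmatrix}dt,
\]
where the integrals are taken over the first chord. The systems $\{J_1,J_2\}$ and $\{J_1^2,J_1J_2,J_2^2\}$
have constant nonzero Wronskians. So their unit combinations have norm at least $T^{-C}$ in $L^2(I')$, and
their Gram matrices with weight $w$ are bounded below by $e^{-CTH}$. Choosing $q$ in their spans, we can make
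the first integral any vector, and the second any traceless matrix, at a cost of $e^{CTH}$. Jacobi
coordinates and disc coordinates differ at the two endpoints by bounded isomorphisms, which $u$ does not
change. This gives (1) and (2).
\end{proof}

\subsection*{The probability of a degenerate loop}

\begin{lem}\label{LemProb}
Fix a disc, $\alpha$, and $H\geq T^{100}$ with $T$ large. The probability that some $e^{-H}$--simple loop of
duration at most $T$ starts in the core and satisfies \eqref{resonant} is at most $e^{-H}$.
\end{lem}

\begin{proof}
Let $\eta:=\exp(-H^{1.2})$. Call $(z,\omega)$ {\em bad} if $z$ starts a $\frac12e^{-H}$--simple loop with
gap at most $e^{CT}\eta$ and $|\Theta_\alpha(P)|\leq2\exp(-H^{1.15})$. If $\omega$ belongs to the event of
the lemma, then $(z,\omega)$ is bad for all $z$ in a disc of radius $\eta$. By Fubini's theorem, it is enough
to show that for each $z$ the bad $\omega$ have probability at most $\eta^2\exp(-H^{1.05})$.

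Let $\beta:=\exp(-H^{1.06})$. We separate two cases.
\begin{enumerate}[(a)]
\item $|P_{12}|\leq\beta$. Let $\Theta:=P_{12}$ and $W:=H^{1.02}$. If $\delta P=PE_{12}$ then
$\delta\Theta=P_{11}$. Also $|P_{11}|\geq e^{-CT}$, because $|\det P|\geq e^{-CT}$ and $\|P\|\leq e^{CT}$.
\item $|P_{12}|>\beta$. Let $\Theta:=\Theta_\alpha(P)$ and $W:=H^{1.06}$. If $\delta P=PE_{21}$ then
$\delta\Theta=-P_{12}$.
\end{enumerate}
Let $\mathcal L$ be the linear map which sends a perturbation to $(\delta F,\delta\Theta)\in\R^3$. Its norm
with respect to $C^2$ is at most $e^{CT}$. In both cases, Lemma \ref{LemControl} gives three perturbations
with $\|\cdot\|_G\leq e^W$ whose images under $\mathcal L$ have determinant at least $e^{-W}$ in modulus.

Expand them in the basic perturbations $e_\xi V_j$ or $e_\xi$ using (G3), and expand the determinant
multilinearly. The terms which involve some $|\xi|>(CW)^{s'}$ contribute less than $e^{-W}/2$. So there are
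three basic perturbations with $|\xi|\leq(CW)^{s'}$ whose determinant is at least $e^{-CW}$ in modulus. Their
amplitudes in our family are at least $a\exp(-CW^{1.01})$. Thus the Jacobian of $(F(z),\Theta)$ with respect
to the three corresponding coordinates of $\omega$ is at least $\exp(-CW^{1.01})$ in modulus.

There are at most $W^C$ such triples. Fix one, fix the remaining coordinates, and fix one of $O(T)$ windows
of length $t_0/2$ for the duration of the loop. Cut $[-1,1]^3$ into cubes of side $\exp(-C'W^{1.01})$, with
$C'$ large. In one cube, the loops under consideration are continuations of each other. The map
$(F(z),\Theta)$ has $C^2$ norm at most $e^{CT}$ in the three coordinates. So it is injective on the cube, with
Jacobian at least $\exp(-CW^{1.01})$.

The bad parameters are mapped into a box of volume $e^{CT}\eta^2\beta$ in case (a), and of volume
$e^{CT}\eta^2\exp(-H^{1.15})$ in case (b). Summing over all choices, their probability is at most
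\[
\eta^2\exp(CH^{1.04}-H^{1.06})+\eta^2\exp(CH^{1.08}-H^{1.15}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmTypical}]
Sum Lemma \ref{LemProb} over the discs, over the $O(T^4\log T)$ choices of $(\alpha,H)$, and over integers
$T$. The Borel--Cantelli lemma and Lemma \ref{LemDescent} give (D).

In particular, almost surely all simple closed orbits are nondegenerate. A pair of such orbits has a locally
unique continuation, whose periods $\ell_1,\ell_2$ are continuous in $\omega$ and $C^1$ in each coordinate.
By second countability, countably many continuations account for all pairs. For geodesic flows we only
consider pairs with different traces in $S$.

Some smooth perturbation changes $\ell_1$ to first order and does not change $\ell_2$. For a vector field,
change the speed near a point of the first orbit. For a metric, use a bump function near a point of the first
geodesic which is not on the second. The basic perturbations span a dense subspace. So for each rational
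$q$, at every $\omega$ some partial derivative of $\ell_1-q\ell_2$ is nonzero. By Fubini's theorem,
$\ell_1\neq q\ell_2$ almost surely. This gives (I).
\end{proof}

\part{Most closed orbits are hyperbolic}

In this part $\vf$ is a fixed flow which satisfies (D).

\section{Closed orbits in a small Bowen ball}

\begin{prop}\label{PropBezout}
Let $\e>0$. For all large $T$ and all $y\in M$, at most $e^{\e T}$ simple closed orbits of period at most
$T$ meet the set $\{x:d(\vf^tx,\vf^ty)\leq e^{-\e T}\text{ for }0\leq t\leq T\}$.
\end{prop}

\begin{proof}
Sort these orbits into $O(T)$ groups, so that periods in a group differ by less than a small constant. Fix a
group, and a point $x_0$ of the set whose orbit is in the group, with period $\ell_0$. If another orbit in
the group has period $\ell$, then $d(\vf^\ell x_0,x_0)\leq4e^{-\e T}$. Hence $|\ell-\ell_0|\leq Ce^{-\e T}$.

Fix a large integer $q$. Place discs orthogonal to the flow at the points $\vf^{i\ell_0/q}x_0$, $i\in\Z/q\Z$,
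and let $F_i$ be the holonomy from the $i$-th disc to the next one. Define
\[
\Phi(z_0,\dots,z_{q-1}):=(F_i(z_i)-z_{i+1})_{i\in\Z/q\Z}.
\]
Let $R_T:=e^{\e T/2}$. If $q=q(\e)$ is large, then by (G2) the map $\Phi$ is defined on the ball of radius
$1/R_T$, and $\|D^m\Phi\|\leq R_T^m\,m!^{s'}$ there.

Each orbit $\gamma$ in the group gives a zero $z$ of $\Phi$ with $|z|\leq Ce^{-\e T}$, and different orbits
give different zeroes. We have
\[
|\det D\Phi(z)|=|\det(I-P_\gamma)|\geq\Delta:=\exp(-\exp T^{3/4}).
\]
For large $T$ it follows that $\|D\Phi(z)^{-1}\|\leq\Delta^{-2}$, while $\|D^2\Phi\|\leq\Delta^{-1}$. So
$\Phi$ is injective on $B(z,\Delta^4)$, and the balls $B(z,\Delta^4/2)$ are pairwise disjoint. By the inverse
function theorem, a map which is $\Delta^7$--close to $\Phi$ in $C^1$ has a nondegenerate zero in each of
these balls.

Take for this map the Taylor polynomial of $\Phi$ at $0$ of degree $m:=\lceil\exp T^{4/5}\rceil$. On the ball
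of radius $\rho:=2Ce^{-\e T}$, its $C^1$ error is at most
\[
R_T(m+1)^{s'}\bigl(R_T\,\rho\, m^{s'-1}\bigr)^m\leq2^{-m}\leq\Delta^7 .
\]
By B\'ezout's theorem it has at most $m^{2q}$ nondegenerate zeroes. So the total number of orbits is
$O(Tm^{2q})=e^{o(T)}$.
\end{proof}

\section{Charts and idle points}\label{SecCharts}

\subsection*{Charts}
Let $G:=\vf^N$, extended smoothly to $\T^D$, so that $\|DG\|\leq e^{CN}$. Fix an integer $\kappa\geq2$. A
{\em cell} is a $C^\kappa$ map $\psi:[0,1]^3\to M$ with $\|D^j\psi\|\leq\rho$ for $1\leq j\leq\kappa$. We use
two results of Yomdin, the reparametrization lemma \cite{Y87,Gr,Bu08} and the quantitative Sard theorem
\cite{Y83}. Their derivation from the algebraic lemma is recalled in the appendix.

\begin{lem}\label{LemYomdin}
There is $K=K(\kappa,D)$ such that the following holds for every cell $\psi$, once $\rho$ is small enough in
terms of $G$ and $\kappa$. Let $K':=Ke^{3CN/\kappa}$.
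\begin{enumerate}[$(1)$]
\item If $B$ is a ball of radius $\rho$, then $(G\psi)^{-1}B$ is covered by the images of at most $K'$ maps
$\theta:[0,1]^3\to[0,1]^3$ such that $\|D\theta\|\leq1$ and $G\psi\theta$ is a cell.
\item The set $\{G\psi(u):\|D(G\psi)(u)\|\leq\rho\}$ is covered by at most $K'$ balls of radius $\rho$.
\end{enumerate}
\end{lem}

Given $\e>0$, we choose $\kappa$ and then $N$ so that $K'\leq e^{\e N}$, and then we choose $\rho$.

\defn{Chart of depth $n$} A map $\psi:[0,1]^3\to M$ such that $G^n\psi$ is a cell and
$\|D(G^i\psi)\|\leq\rho$ for $0\leq i\leq n$. Finitely many charts of depth $0$ cover $M$.

\begin{lem}\label{LemRefine}
Let $\psi$ be a chart of depth $n$, and let $L:=pN$. The following sets are covered by charts $\psi\theta$
of depth $n+p$, in the stated numbers.
\begin{enumerate}[$(1)$]
\item The points $x=\psi(u)$ with $d(G^ix,G^iy)\leq\rho$ for $n<i\leq n+p$, where $y$ is given: $e^{\e L}$
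charts.
\item The whole image of $\psi$, if $p$ is large: $e^{(h+2\e)L}$ charts.
\item The points $\psi(u)$ with $\|D(G^i\psi)(u)\|\leq\Gamma\rho$ for $n\leq i\leq n+p$:
$\lceil\Gamma\rceil^3e^{2\e L}$ charts.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply Lemma \ref{LemYomdin}(1) $p$ times. For (2), use (1) and a $(p,\rho)$--spanning set for $G$
with at most $e^{(h+\e)L}$ points.

For (3), cut the cube into $\lceil\Gamma\rceil^3$ subcubes, which reduces us to $\Gamma=1$. The bound on the
derivatives at the points in question survives composition with any $\theta$, because $\|D\theta\|\leq1$. So
at each of the $p$ steps, Lemma \ref{LemYomdin}(2) puts their images in $e^{\e N}$ balls, and Lemma
\ref{LemYomdin}(1) gives $e^{\e N}$ charts for each ball.
\end{proof}

A chart of depth at least $T/N$ can be cut into $O(e^{3\e T})$ pieces to which Proposition \ref{PropBezout}
applies. So for large $T$,
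\begin{equation}\label{perchart}
\text{such a chart meets at most $e^{5\e T}$ closed orbits of period at most $T$.}
\end{equation}
Together with Lemma \ref{LemRefine}(2), this gives
\begin{equation}\label{rate}
\pi(T)\leq e^{(h+o(1))T},
\end{equation}
which proves Theorem \ref{ThmCriterion} when $h=0$. From now on $h>0$.

\subsection*{Full families}
A {\em full family} consists of a sequence of times $T\to\infty$, and sets $\mathcal O_T$ of simple closed
orbits of period at most $T$, with $\#\mathcal O_T\geq e^{(h-o(1))T}$. Let $m_T$ be the probability measure
proportional to $\sum_{\gamma\in\mathcal O_T}\int_\gamma dt$. By \eqref{rate}, the orbits of period less than
$T/2$ have $m_T$--measure $o(1)$. We pass to a subsequence so that $m_T$ converges weakly to a measure $\mu$.

\begin{lem}\label{LemMME}
The measure $\mu$ has maximal entropy.
\end{lem}

\begin{proof}
Let $\mathcal Q$ be a finite partition with diameter less than $\rho$ and $\mu$--null boundary, and let
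$\mathcal Q_n:=\bigvee_{i<n}G^{-i}\mathcal Q$. Take $n=\lceil T/N\rceil+1$. By Lemma \ref{LemRefine}(1) and
\eqref{perchart}, an atom of $\mathcal Q_n$ meets at most $e^{7\e T}$ orbits of $\mathcal O_T$. Each orbit has
measure at most $CT/\#\mathcal O_T$. Therefore $H_{m_T}(\mathcal Q_n)\geq(h-7\e-o(1))T$.

Since $m_T$ is invariant, $H_{m_T}(\mathcal Q_n)/n\leq H_{m_T}(\mathcal Q_q)/q$ for $q\leq n$. Letting
$T\to\infty$ and then $q\to\infty$ gives $h_\mu(G)\geq(h-7\e)N$, and $\e$ is arbitrary.
\end{proof}

\subsection*{Idle points}
Let $\mathcal N_y$ be the plane orthogonal to the flow at $y$. The {\em linear Poincar\'e flow}
$A^t:\mathcal N_y\to\mathcal N_{\vf^ty}$ is $D\vf^t$ followed by orthogonal projection. By Lemma \ref{LemMME}
and Ruelle's inequality for $\vf$ and for its inverse, the exponents of $A^t$ satisfy
\begin{equation}\label{exponents}
\lambda^+\geq h,\qquad\lambda^-\leq-h\qquad\text{$\mu$--almost everywhere.}
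\end{equation}
Let $c:=h/12$.

\defn{Idle point} A point $y$ is {\em $(L,T)$--idle} if every $v\in\mathcal N_y$ satisfies
\[
\max_{0\leq t\leq L}|A^tv|\leq e^{cL}\max_{0\leq t\leq T/2}|A^{-t}v| .
\]
Vectors may well expand near an idle point. They just do not become much longer than they were in the past.

\begin{lem}\label{LemIdle}
For every $0<\eta<1$ there are arbitrarily large $L$ such that the set of $(L,T)$--idle points has
$m_T$--measure at most $2\eta$ for all large $T$.
\end{lem}

\begin{proof}
Use the charts for $\e:=\eta h/100$. Let $L=pN$ be large, and let $n:=\lceil T/2L\rceil$. Let $E$ be the set
of $x$ such that $\vf^{jL}x$ is idle for at least $\eta n$ of the indices $n\leq j<2n$. If the idle points
have measure more than $2\eta$, then $m_T(E)\geq\eta$ by invariance. So it is enough to show that
$m_T(E)\to0$.

Suppose that $x=\psi(u)$, where $\psi$ has depth $jp$, $j\geq n$, and $\vf^{jL}x$ is idle. Let $v=D\psi(u)w$
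with $|w|=1$. Then $|D\vf^tv|\leq C_N\rho$ for $0\leq t\leq jL$, where $C_N$ depends only on $N$. By
idleness, the normal component of $D\vf^tv$ is at most $C_Ne^{cL}\rho$ for $jL\leq t\leq(j+1)L$. The
coefficient of the generator in $D\vf^tv$ has $t$--derivative bounded by a constant times the normal
component. Hence $|D\vf^tv|\leq e^{2cL}\rho$ on this interval, provided $L$ is large. By Lemma
\ref{LemRefine}(3), such points are covered by $e^{(h/2+3\e)L}$ charts of depth $(j+1)p$.

Fix the set of idle indices, in one of at most $2^n$ ways. Use the last estimate at the idle indices, and
Lemma \ref{LemRefine}(2) at the other indices $j<2n$. This covers $E$ by at most
\[
C_\rho\,2^n\exp\bigl(2nL(h+3\e)-\eta nLh/2\bigr)
\]
charts of depth $2np\geq T/N$. By \eqref{perchart}, for large $L$ and then large $T$, the set $E$ meets at
most $\exp[(h+10\e-\eta h/4)T]\leq\exp[(h-\eta h/10)T]$ orbits of $\mathcal O_T$. The family is full, so
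$m_T(E)\to0$.
\end{proof}

\section{Pesin blocks}

We keep the full family and the limit measure $\mu$ of \S\ref{SecCharts}, and let $\chi:=c/4=h/48$.

\begin{prop}\label{PropPesin}
For all $\delta,\vartheta>0$ there is $K$ such that for all large $T$, every $y$ outside a set of
$m_T$--measure $\vartheta$ lies on a saddle, whose splitting $\mathcal N=E^s\oplus E^u$ satisfies
\[
\|A^t|_{E^s(\vf^by)}\|,\ \|A^{-t}|_{E^u(\vf^by)}\|\leq Ke^{\delta|b|-\chi t},\qquad
|\sin\measuredangle(E^s,E^u)|(\vf^by)\geq K^{-1}e^{-\delta|b|}
\]
for all $b\in\R$ and $t\geq0$.
\end{prop}

\begin{proof}
Fix $C_0$ so that $\|A^t\|\leq e^{C_0L}$ whenever $L\geq1$ and $|t|\leq L+1$. Let $\varsigma>0$ be small in
terms of $c/C_0$. It will be made smaller in Step 3.

\medskip\noindent
{\sc Step 1: Good points.} Call a nonzero $v\in\mathcal N_y$ {\em active} if
$\max_{0\leq t\leq L+1}|A^tv|\geq\frac12e^{cL}|v|$. Let $U_L$ be the set of $y$ such that for every
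$L'\in[L,L+1]$ we have $\|A^{L'}_y\|>e^{cL}$, and every active $v\in\mathcal N_y$ satisfies
\begin{equation}\label{active}
|A^{2L'}v|>e^{cL}|A^{L'}v|,\qquad
\frac{|\det A^{2L'}_y|}{|A^{2L'}v|}<e^{-cL}\,\frac{|\det A^{L'}_y|}{|A^{L'}v|}.
\end{equation}
The set $U_L$ is open, by compactness.

Suppose $y$ is Oseledets regular and satisfies \eqref{exponents}. Write an active unit vector as
$\alpha e^u+\beta e^s$ in the Oseledets basis. The stable part stays below $e^{o(L)}$ up to time $2L+2$. So
activity forces $|\alpha|e^{\lambda^+L}\geq e^{cL-o(L)}$, and the unstable part dominates at times $L'$ and
$2L'$. Between these times $|A^tv|$ changes by the factor $e^{\lambda^+L+o(L)}$, and $|\det A^t|/|A^tv|$ by
the factor $e^{\lambda^-L+o(L)}$. Hence $y\in U_L$ for all large $L$, and $\mu(U_L)\to1$.

Call $y$ {\em good} if $y\in U_L$ and $y$ is not $(L,T)$--idle. By Lemma \ref{LemIdle}, we can fix a large
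$L$ so that the bad points have $m_T$--measure at most $\varsigma^2$ for all large $T$.

\medskip\noindent
{\sc Step 2: One vector expands after every good point.} On an orbit of period $\ell\geq T/2$, let
$n:=\lfloor\ell/L\rfloor$ and $L':=\ell/n\in[L,L+1]$. The map $\vf^{L'}$, defined orbit by orbit, preserves
the restriction of $m_T$ to these orbits. Let $y_j:=\vf^{jL'}y$, and call $j$ good if $y_j$ is good. By the
maximal inequality, every $y$ outside a set of measure $\varsigma+o(1)$ satisfies
\begin{equation}\label{pliss}
\#\{0\leq i<j:\ i\text{ is bad}\}\leq\varsigma j\qquad\text{for all }j\geq1 .
\end{equation}
Fix such a $y$. Since $y_{j+n}=y_j$, any $n$ consecutive indices include at most $\varsigma n$ bad ones.

Let $v_0$ be a unit vector which is most expanded by $A^{L'}_y$, and put
\[
v_j:=A^{jL'}v_0,\qquad\nu_j:=|\det A^{jL'}_y|/|v_j| .
\]
Always $\nu_{j+1}\leq e^{C_0L}\nu_j$. If $j$ is good and $v_j$ is active, then by \eqref{active}
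\begin{equation}\label{step}
|v_{j+2}|>e^{cL}|v_{j+1}|,\qquad\nu_{j+2}<e^{-cL}\nu_{j+1},
\end{equation}
and in particular $v_{j+1}$ is active.

\medskip\noindent
{\sc Claim.} {\em If $j$ is good, then $v_j$ is active.}

\medskip\noindent
{\em Proof.} We use induction. The index $0$ is good by \eqref{pliss}, so $v_0$ is active. If all indices
before $j$ are good, then $v_j$ is active by \eqref{step}. Otherwise $j\geq1/\varsigma$, by \eqref{pliss}.

Let $i:=\max\{0,j-\lfloor n/2\rfloor\}$, so that $j-i\geq1/\varsigma$ for large $T$. By \eqref{pliss},
\eqref{step} and the induction hypothesis, $\nu_{l+1}<e^{-cL}\nu_l$ for all $l\in[i,j)$ with at most
$4\varsigma(j-i)$ exceptions. Since $\varsigma$ is small,
\[
\nu_j/\nu_i\leq e^{-cL(j-i)/2}\leq e^{-C_0L}.
\]
The point $y_j$ is not idle. So some $v\in\mathcal N_{y_j}$ satisfies $|A^{-t}v|\leq1$ for $0\leq t\leq T/2$,
and $\max_{0\leq t\leq L}|A^tv|>e^{cL}$. Let $w$ be the component of $v$ orthogonal to $v_j$. We have
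$(j-i)L'\leq T/2$, so
\[
|w||v_j|=|v\wedge v_j|\leq|\det A^{(j-i)L'}_{y_i}|\,|v_i| .
\]
In other words, $|w|\leq\nu_j/\nu_i$. Thus $|A^tw|\leq1$ for $0\leq t\leq L$. The component of $v$ along
$v_j$ has length at most $1$, and it must reach length $e^{cL}-1$. So $v_j$ is active, which proves the
claim.

\medskip
By the claim and \eqref{pliss}, $|v_j|$ grows and $\nu_j$ decays exponentially. As $\nu_j$ bounds the smaller
singular value of $A^{jL'}_y$ from above, the orbit is a saddle. The direction of $v_j$ tends to $E^u$.
Applying \eqref{step} with $j=mn$ and letting $m\to\infty$ gives $\|A^{L'}|_{E^u(y_1)}\|\geq e^{cL}$. By
invariance, and since $L$ is large, every $y$ outside a set of measure $2\varsigma$ lies on a saddle and
satisfies
\begin{equation}\label{Eu}
\|A^L|_{E^u(y)}\|\geq e^{cL/2}.
\end{equation}

\medskip\noindent
{\sc Step 3: Temperedness.} Apply the maximal inequality to $\vf^L$ and $\vf^{-L}$. For $y$ outside a set of
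measure $4\sqrt\varsigma$, inequality \eqref{Eu} fails at $\vf^{jL}y$ for at most $m\sqrt\varsigma$ indices
$j$ in each of $[0,m)$ and $(-m,0]$, for every $m$. The interval $[b-t,b]$ then contains at most
$\sqrt\varsigma(2|b|+t)/L+2$ failing blocks. So $E^u$ is expanded along this interval by at least
\[
K^{-1}\exp\bigl[ct/2-(C_0+c)\sqrt\varsigma\,(2|b|+t)\bigr],\qquad K=K(L).
\]
For small $\varsigma$ this is the required bound on $E^u$. The same argument for the inverse flow gives the
bound on $E^s$.

Finally, suppose $\delta<\chi/2$, and let $t:=C(1+\log K+\delta|b|)$ with $C$ large. At $\vf^by$, the map
$A^t$ sends the unit vectors of $E^u$ to vectors of length at least $2$, and those of $E^s$ to vectors of
length at most $1$. So the angle is at least $e^{-Ct}$. Renaming $\delta$ and $K$ completes the proof.
\end{proof}

If the exceptional orbits in (P3) had upper growth rate $h$, they would form a full family along some
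sequence of times. This contradicts Proposition \ref{PropPesin}, so (P3) holds.

\part{Symbolic dynamics}

We now assume (D), (I) and $h>0$, and prove (P1) and (P2). Let $\mathcal O_T$ be the set of all simple closed
orbits of period at most $T$. These sets form a full family, by \cite[Thm 1.1]{LS}. It is enough to show that
every sequence $T\to\infty$ has a subsequence along which (P2) holds. Indeed, (P2) with $F=1$, together with
\eqref{rate}, gives (P1). We pass to subsequences freely, and assume $m_T\to\mu$.

\section{A Markov partition which sees most closed orbits}

\subsection*{The section}
The ergodic measures of maximal entropy $\mu_1,\mu_2,\ldots$ are at most countable in number
\cite[Thm 6.2]{LS}. Let $\mu_*$ be a convex combination of all of them with positive weights.

Take concentric standard Poincar\'e sections $\Lambda_b$, with radii $b\in[b_0,5b_0]$
\cite[Lemma 2.7]{LS}. Let $\mathfrak S_b$ be the singular set of $\Lambda_b$. The proof of
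\cite[Thm 2.8]{LS} establishes two facts. First, $\Lambda_b$ is adapted to $\mu_*$ for almost every $b$.
Second, there are finitely many functions $D_j$, which do not depend on $b$, such that
\[
\dist(x,\mathfrak S_b)\geq C^{-1}\min_j|D_j(x)-b|\qquad(x\in\Lambda_b).
\]
Let $n_T^b$ be the uniform probability measure on the points of $\Lambda_b$ which lie on orbits of
$\mathcal O_T$. The number of these points is comparable to the sum of the periods, uniformly in $b$. So the
second fact gives $\iint\dist(x,\mathfrak S_b)^{-1/2}dn_T^b\,db\leq C$. By Fatou's lemma, we can fix
$b\in[b_0,2b_0]$ and a subsequence so that $\Lambda:=\Lambda_b$ is adapted to $\mu_*$, and
\begin{equation}\label{boundary}
\int\dist(x,\mathfrak S)^{-1/2}\,dn_T\leq C .
\end{equation}
We have dropped $b$ from the notation. Let $f$ be the Poincar\'e map of $\Lambda$, and $R$ its roof function.

\subsection*{The coding}
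Apply the construction of \cite[\S\S3--5]{LS} to $\Lambda$ and $\mu_*$, with hyperbolicity parameter
$\chi_0:=\chi/2$ and a small parameter $\epsilon$. It produces an invariant set $\NUH^\#\subset\Lambda$ which
has full measure for the measures induced by the $\mu_i$. This set contains every periodic point whose orbit
avoids $\mathfrak S$ and is a saddle with exponents of modulus at least $\chi$.

The size $Q_\epsilon(x)$ of the Pesin chart at $x$ satisfies
\begin{equation}\label{Q}
Q_\epsilon(x)\geq C^{-1}\min\Bigl\{\Bigl(\frac{|\sin\measuredangle(E^s,E^u)|}{S_+(x)+S_-(x)}\Bigr)^{C},\
\dist(x,\mathfrak S)\Bigr\},
\end{equation}
where $S_\pm^2=\sum_{j\geq0}e^{2j\chi_0\inf R}\|df^{\pm j}|_{E^{s/u}}\|^2$. For the tempered function of
\cite[Lemma 3.4]{LS} we take $q_\epsilon(x):=\epsilon\inf_{n\in\Z}e^{\epsilon|n|/3}Q_\epsilon(f^nx)$.

The construction gives a countable family $\mathscr R$ of disjoint sets which covers $\NUH^\#$, and a locally
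compact Markov shift $(\Sigma,\sigma)$ with alphabet $\mathscr R$. A sequence is {\em regular} if some symbol
recurs infinitely often in its past and some symbol recurs infinitely often in its future. We need the
following properties.
\begin{enumerate}[(C1)]
\item There is a H\"older map $\wh\pi:\Sigma\to\Lambda$ with $\wh\pi\sigma=f\wh\pi$, which is finite-to-one
on regular sequences. The roof $r:=R\circ\wh\pi$ is H\"older, and bounded away from $0$ and $\infty$.
\item The itinerary $\iota:\NUH^\#\to\Sigma$ with respect to $\mathscr R$ satisfies
$\wh\pi\iota=\mathrm{id}$.
\item For each $t>0$, only finitely many elements of $\mathscr R$ meet $\{q_\epsilon\geq t\}$.
\item Two periodic sequences with the same image under $\wh\pi$ and the same zeroth symbol are equal.
\item There is a relation $\sim$ on $\mathscr R$, under which each symbol is related to finitely many
symbols, with two properties. If $a_i\sim a_i'$ for all $i$, then $\wh\pi a=\wh\pi a'$. The converse holds
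when $a$ and $a'$ are regular.
\end{enumerate}
Properties (C1) and (C2) are in \cite[\S5]{LS}. We derive (C3)--(C5) from \cite{LS} in the appendix.

\begin{lem}\label{LemTight}
For every $\vartheta>0$ there is a finite set $\mathscr F\subset\mathscr R$ such that, for all large $T$,
$n_T\{x\in\NUH^\#:\iota(x)_0\in\mathscr F\}\geq1-\vartheta$.
\end{lem}

\begin{proof}
By \eqref{boundary} and the invariance of $n_T$, the set of $x$ such that
$\dist(f^nx,\mathfrak S)<te^{-\epsilon|n|/3}$ for some $n$ has measure at most $C\sqrt t$. The derivatives of
the iterates of $f$ are conjugate to $A^t$ by uniformly bounded isomorphisms. So Proposition \ref{PropPesin},
with $\delta$ small in terms of $\epsilon$, bounds the first term in \eqref{Q} at $f^nx$ from below by
$t'e^{-\epsilon|n|/3}$, for all $n$ and all $x$ outside a set of measure $\vartheta/2$. Here $t'>0$ does not
depend on $T$. Thus $q_\epsilon$ is bounded below outside a set of measure $\vartheta$, and (C3) applies.
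\end{proof}

\section{The count}

\subsection*{Periodic points of Markov shifts}
Let $\Sigma^{(2)}$ be the set of pairs $(a,a')\in\Sigma\times\Sigma$ with $a_i\sim a'_i$ for all $i$. By (C5)
this is a locally compact Markov shift. Its two coordinates have the same image in $\Lambda$, so they define
the same roof $r$. The {\em period} of a periodic sequence will always mean its least period under the
suspension flow with roof $r$.

Let $Y$ be an irreducible component of $\Sigma$ or of $\Sigma^{(2)}$. Finite-to-one factors preserve
entropy. So by (C1) and Abramov's formula, every invariant probability measure $\nu$ on $Y$ satisfies
$h_\nu(\sigma)\leq h\int r\,d\nu$.

\defn{Maximal component} A component $Y$ such that equality holds for some $\nu$. This $\nu$ is an
equilibrium measure for $-hr$, with pressure zero, and it is unique and ergodic \cite{BS}. We write
$\bar\nu:=\nu/\int r\,d\nu$, and
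\[
P^Y_T:=he^{-hT}\sum_{y\in Y\text{ periodic, of period}\,\leq T}\delta_y .
\]

\begin{lem}\label{LemRenewal}
If $Y$ is maximal, then $P_T^Y(K)\to\bar\nu(K)$ for every compact open $K\subset Y$.
\end{lem}

\begin{proof}
The suspension of $\nu$ is mixing. Otherwise, by \cite[Thm 7.1]{LS} and \cite{LLS}, we would have
$e^{i\theta r}=w/w\circ\sigma$ with $w$ continuous and $\theta\neq0$. All periods in $Y$ would then lie in
$(2\pi/\theta)\Z$. But $Y$ has infinitely many periodic orbits, and they project to infinitely many closed
orbits of $\vf$. This contradicts (I).

We now refine the argument of \cite[\S8]{LS}. For every large $m$, the set $K$ is a finite union of
cylinders $A$ on the coordinates $[-m,m]$. The set $A\cap\sigma^{-n}A$ is the disjoint union of the cylinders
$C_y:=[y_{-m},\dots,y_{n+m}]$, where $y\in A$ and $\sigma^ny=y$. By \cite{BS} (see also \cite[\S3]{LLS}), the
one-sided marginal of $\nu$ is a $g$--measure such that $\log g$ has summable variations and is cohomologous
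to $-hr$. Hence there are $\delta_m\to0$, which do not depend on $n$, $A$ or $y$, such that
\begin{equation}\label{gibbs}
\nu(C_y)=e^{\pm\delta_m}e^{-hr_n(y)}\nu(A),\qquad|r_n-r_n(y)|\leq\delta_m\text{ on }C_y .
\end{equation}
Here $r_n$ is the $n$-th Birkhoff sum.

Let $\varrho:=\sum_{n\geq1}(r_n)_*(\nu|_{A\cap\sigma^{-n}A})$, a measure on $\R$. For $0<\beta<\inf r$, mixing
applied to the set $A\times[0,\beta)$ says that
\[
\int(\beta-|t'-t|)_+\,d\varrho(t')\longrightarrow\beta^2\nu(A)\bar\nu(A)\qquad(t\to\infty).
\]
Multiply by $e^{ht}$, integrate over $t\leq T\pm\beta$, and let $\beta\to0$. This gives
\[
he^{-hT}\int_{t'\leq T}e^{ht'}d\varrho(t')\longrightarrow\nu(A)\bar\nu(A).
\]
By \eqref{gibbs}, all limit points of $he^{-hT}\#\{(y,n):y\in A,\ \sigma^ny=y,\ r_n(y)\leq T\}$ are within a
factor $e^{C\delta_m}$ of $\bar\nu(A)$. The pairs in which $n$ is not the least period of $y$ number
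$O(Te^{hT/2})$. Sum over $A$, and let $m\to\infty$.
\end{proof}

\begin{lem}\label{LemInjective}
Let $Y$ be maximal, let $K\subset Y$ be compact and open, and let $p$ be a continuous map from $Y$ to a
metric space. Suppose that:
\begin{enumerate}[$(1)$]
\item $p$ is injective on a set of full $\nu$--measure.
\item Two periodic points with the same image and the same zeroth symbol are equal.
\end{enumerate}
Then, after the removal of a set of $P^Y_T$--measure $o(1)$, the map $p$ is injective on the periodic points
in $K$ of period at most $T$.
\end{lem}

\begin{proof}
Restrict $p$ to these points, and remove all its fibres which have more than one element. On each removed
fibre, choose a permutation $y\mapsto y'$ with no fixed point. Let $J_T$ give mass $he^{-hT}$ to each of the
pairs $(y,y')$. Both marginals of $J_T$ are at most $P^Y_T|_K$. By (2), $J_T$ is carried by the compact set
\[
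\{(y,y')\in K\times K:\ p(y)=p(y'),\ y_0\neq y'_0\}.
\]
Any weak limit of $J_T$ is carried by this set as well. Its marginals are at most $\bar\nu$, by Lemma
\ref{LemRenewal}. So by (1) it is also carried by the diagonal, and it is zero.
\end{proof}

\subsection*{Proof of Theorem \ref{ThmCriterion}}
Let $N_T$ give mass $he^{-hT}$ to each point of $\Lambda$ which lies on an orbit of $\mathcal O_T$. Thus $n_T$
is the normalization of $N_T$.

Let $\nu_i$ be the image under $\iota$ of the probability measure which $\mu_i$ induces on $\Lambda$. It is
ergodic, and it is carried by a maximal component $\Sigma_i$ of $\Sigma$. Let $\bar\mu_i:=\wh\pi_*\bar\nu_i$.
The suspension of $\bar\mu_i$ is $\mu_i$, and $\bar\mu_i(\Lambda)\geq1/\sup R$.

\medskip\noindent
{\sc Step 1:} {\em Most itineraries lie in finitely many maximal components.}

The measures $\iota_*(n_T|_{\NUH^\#})$ are shift invariant. By Lemma \ref{LemTight} their masses tend to $1$
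and they are tight, because the sets $\{a:a_0\in\mathscr F\}$ are compact. Pass to a limit $\nu_\infty$. The
suspension of $\nu_\infty$ projects to $\mu$, which has maximal entropy by Lemma \ref{LemMME}. So almost every
ergodic component of $\nu_\infty$ is the measure of a maximal component of $\Sigma$.

Therefore, given $\vartheta>0$, there is a finite set $\mathscr F$ of symbols of maximal components such that
for large $T$,
\begin{equation}\label{most}
N_T\{x\in\NUH^\#:\iota(x)_0\in\mathscr F\}\geq(1-\vartheta)N_T(\Lambda).
\end{equation}
If $x$ is a periodic point in this set, then $\iota(x)$ has the same period as $x$, and it lies in the
component of its zeroth symbol.

\medskip\noindent
{\sc Step 2:} {\em The components other than the $\Sigma_i$ contribute nothing new.}

Let $\Sigma'$ be a maximal component of $\Sigma$, with measure $\nu'$. Its suspension projects to some
$\mu_i$. The image of $\nu'$ under $a\mapsto(a,\iota\wh\pi a)$ is ergodic, and by (C5) it is carried by
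$\Sigma^{(2)}$. So it is the measure of a maximal component $Y\subset\Sigma'\times\Sigma_i$.

Let $p:Y\to\Sigma'$ be the first projection, and let $K:=\{(a,a')\in Y:a_0\in\mathscr F\}$. The map $p$ is
injective on the graph of $\iota\wh\pi$, which has full measure. It satisfies the second hypothesis of Lemma
\ref{LemInjective}, by (C4) and (C5). By Lemma \ref{LemRenewal}, $P_T^Y(K)$ and
$P_T^{\Sigma'}\{a_0\in\mathscr F\}$ have the same limit, namely $\bar\nu'\{a_0\in\mathscr F\}$.

The map $p$ does not increase periods, and it is almost injective on $K$ by Lemma \ref{LemInjective}.
Therefore it is almost onto. More precisely, consider the periodic $a\in\Sigma'$ with $a_0\in\mathscr F$ and
period at most $T$. Outside a set of $P_T^{\Sigma'}$--measure $o(1)$, each of them satisfies
$\wh\pi a=\wh\pi a'$ for some periodic $a'\in\Sigma_i$ of period at most $T$. The symbol $a'_0$ belongs to the
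finite set $\mathscr F'$ of symbols related to $\mathscr F$.

\medskip\noindent
{\sc Step 3:} {\em The upper bound.}

Apply Step 2 to the finitely many components which meet $\mathscr F$, and let $\mathcal I$ be the finite set
of indices $i$ which arise. By \eqref{most} and Lemma \ref{LemRenewal},
\begin{equation}\label{upper}
(1-\vartheta)N_T(\Lambda)\leq\sum_{i\in\mathcal I}P_T^{\Sigma_i}\{a'_0\in\mathscr F'\}+o(1)
\leq\sum_{i\in\mathcal I}\bar\mu_i(\Lambda)+o(1).
\end{equation}
In particular $N_T(\Lambda)$ is bounded. Pass to a weak limit $N_\infty$.

\medskip\noindent
{\sc Step 4:} {\em The lower bound.}

Let $K\subset\Sigma_i$ be compact and open. By (C2) and (C4), Lemma \ref{LemInjective} applies to $\wh\pi$ on
$\Sigma_i$. So $\wh\pi_*(P_T^{\Sigma_i}|_K)\leq N_T$, up to a measure of mass $o(1)$. Letting $T\to\infty$,
and then $K\uparrow\Sigma_i$, gives $N_\infty\geq\bar\mu_i$.

The $\bar\mu_i$ are mutually singular, so $N_\infty\geq\sum_i\bar\mu_i$. Each of them has mass at least
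$1/\sup R$, so their number $k$ is finite. Letting $\vartheta\to0$ in \eqref{upper} shows that
$N_\infty=\sum_i\bar\mu_i$.

\medskip
If $F$ is continuous on $M$, then the function $x\mapsto\int_0^{R(x)}F(\vf^tx)\,dt$ is bounded, and it is
continuous outside the $N_\infty$--null set $\mathfrak S$. Integrating it against $N_T$ gives (P2).
\hfill$\Box$

\section{The constant}

Let $u_{\omega'}:=a'\sum_\xi\omega'_\xi e^{-|\xi|^{1/s}}e_\xi$, where $\omega'$ is uniformly distributed and
independent of $\omega$, and $a'>0$ is so small that $|u_{\omega'}|<1/2$.

\begin{cor}\label{CorOne}
For almost every $(\omega,\omega')$ such that $X_\omega$ has no zeroes and positive entropy, the flow of
$X_\omega/(1+u_{\omega'})$ has a unique measure of maximal entropy, and $\pi(T)\sim e^{hT}/hT$.
\end{cor}

\begin{proof}
Fix $\omega'$. The proof of Theorem \ref{ThmTypical} applies with $V_j/(1+u_{\omega'})$ in place of $V_j$. So
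(D) and (I) hold almost surely, and it remains to show that $k=1$.

Fix $\omega$. By Abramov's formula, the entropy $h(\omega')$ of the time change satisfies
\[
\frac1{h(\omega')}=\min_\mu\frac{\int(1+u_{\omega'})\,d\mu}{h_\mu},
\]
where $\mu$ ranges over the invariant probability measures of $X_\omega$ with positive entropy $h_\mu$. The
minimizers correspond to the measures of maximal entropy of the time change. This function is concave in
$\omega'$, so it has all its partial derivatives at almost every $\omega'$. At such a point, the partial
derivatives determine $\int e_\xi\,d\mu/h_\mu$ for every $\xi$ and every minimizer $\mu$. So they determine
the measure $\mu/h_\mu$, and hence $\mu$.
\end{proof}

\section*{Appendix: Standard proofs}

\subsection*{Proof of (G1)--(G3)}
(G1) is Leibniz's rule, since $j!\,(m-j)!\leq m!$.

For (G2), associate to a map $F$ and a point the series
$\mathcal M_F(z):=\sum_{m\geq1}\|D^mF\|z^m/m!^{s'}$. If $j_1+\dots+j_l=m$ and all $j_i\geq1$, then
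$l!\,j_1!\cdots j_l!\leq m!$. So by Fa\`a di Bruno's formula, $\mathcal M_{F\circ F'}$ is majorized
coefficientwise by $\mathcal M_F\circ\mathcal M_{F'}$. Each of our maps has $\mathcal M_F(z)\leq Cz$ for
$0\leq z\leq1/C$. Hence a composition of $n$ of them has $\mathcal M(C^{-n})\leq1$.

For (G3), extend $F$ to $\T^D$ using an analytic tubular retraction and a cut-off of class $s'$. Integrate by
parts $m$ times in the formula for the Fourier coefficient, with $m\approx|\xi|^{1/s'}/C$.\hfill$\Box$

\subsection*{Proof of Lemma \ref{LemYomdin}}
The algebraic lemma \cite{Gr,Bu08} says the following. A compact semi-algebraic subset of a unit cube, of
dimension at most $3$, is the union of the images of boundedly many maps defined on $[0,1]^3$ whose
derivatives of orders $1,\dots,\kappa$ are bounded by $1$. The bound depends only on $\kappa$, the ambient
dimension, and the complexity of the set.

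If $\rho$ is small, then $\|D^\kappa(G\psi)\|\leq Ke^{CN}\rho$. Cut $[0,1]^3$ into $Ke^{3CN/\kappa}$ subcubes,
and rescale each to unit size. On each of them, $\rho^{-1}G\psi$ is within $C^\kappa$--distance $1$ of a
polynomial $p$ of degree less than $\kappa$.

For (1), apply the algebraic lemma to the graph of $p$ over $p^{-1}(B')$, where $B'$ is the ball of radius
$2$ concentric with $\rho^{-1}B$. Then subdivide into boundedly many pieces.

For (2), note that the points in question lie in $\{\|Dp\|\leq2\}$, and apply the algebraic lemma to this
set. On the image of each resulting map, $p$ varies by a bounded amount. So the image of this piece under
$G\psi$ lies in boundedly many balls of radius $\rho$.\hfill$\Box$

\subsection*{Proof of (C3)--(C5)}
We use the notation of \cite{LS}, and numbered statements refer to that paper. For a double chart $v$ we
write $\Psi_v$ for its Pesin map, and $\eta_v:=p^u\wedge p^s$.

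\medskip\noindent
(C3): Suppose $q_\epsilon(x)\geq t$. By the proof of Proposition 4.4, $x$ belongs to some $Z(v)$ with
$v=\Psi_{x_0}^{p^u,p^s}$ and $\min\{D(x_0),p^u,p^s\}\geq e^{-\epsilon/3}t$. There are finitely many such $v$,
by Proposition 4.3(1). Each $Z(v)$ is a finite union of elements of $\mathscr R$, by Proposition 5.2.

\medskip\noindent
(C4): Suppose $a,a'\in\Sigma$, $\wh\pi a=\wh\pi a'=x$ and $a_0=a'_0$. We first show that the sequence $a''$
with the past of $a$ and the future of $a'$ also projects to $x$.

Choose points $x_n$ and $x_n'$ whose itineraries agree with $a$ and $a'$, respectively, on $[-n,n]$. Both
sequences of points tend to $x$. By the Markov property (Proposition 5.3), the itinerary of the Smale bracket
$[x_n,x'_n]$ agrees with $a''$ on $[-n,n]$. So $[x_n,x'_n]\to\wh\pi a''$. In one fixed Pesin chart, the bracket
is the intersection of a vertical $\frac12$--Lipschitz graph through $x_n$ and a horizontal one through
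$x'_n$. Hence $[x_n,x_n']\to x$.

Now suppose that $a\neq a'$ and that both are fixed by $\sigma^n$. Splicing twice shows that the sequence
which equals $a'$ on $[0,mn]$, and equals $a$ elsewhere, projects to $x$. These sequences are regular, and
they are distinct for $m=1,2,\dots$. This contradicts (C1).

\medskip\noindent
(C5): Let $\sim$ be affiliation. Two symbols are affiliated if they are contained in sets $Z(w)$ and $Z(w')$
which intersect. The proof of Theorem 5.6(5) shows that this relation is locally finite, and that regular
sequences with the same image are affiliated at every coordinate.

The other direction is the Bowen property, proved for diffeomorphisms in \cite{BB}. Suppose $a_i\sim a_i'$ for
all $i$. By Lemma 5.4 there is a generalized pseudo-orbit $\{v_i\}$ with $a_i\subset Z(v_i)$. For each $i$,
take $w,w'$ with $a_i\subset Z(w)$, $a_i'\subset Z(w')$ and $Z(w)\cap Z(w')\neq\varnothing$. Then $Z(w)$ also
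meets $Z(v_i)$.

By the proof of Theorem 4.2, $Z(w')$ lies in the image under $\Psi_{w'}$ of the square of radius
$10^{-2}\eta_{w'}$. By Theorem 4.5(4)--(5), the sizes $\eta_{w'},\eta_w,\eta_{v_i}$ are nearly equal, and each
of the two changes of charts is nearly $\pm\mathrm{Id}$ plus a translation of length at most $10^{-1}\eta$. So
$Z(w')$ lies in the image under $\Psi_{v_i}$ of the square of radius $\eta_{v_i}/2$, and so does $Z(v_i)$.
Since $f^i\wh\pi a\in\overline{a_i}$ and $f^i\wh\pi a'\in\overline{a_i'}$, the pseudo-orbit $\{v_i\}$ shadows
both $\wh\pi a$ and $\wh\pi a'$. They are equal, by Theorem 4.2.\hfill$\Box$

\begin{thebibliography}{BCLLY}

\bibitem[AM]{AM} M. Artin, B. Mazur, {\em On periodic points}, Ann. of Math. 81 (1965).

\bibitem[As]{As} M. Asaoka, {\em Abundance of fast growth of the number of periodic points in 2-dimensional
area-preserving dynamics}, arXiv:1603.08639.

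\bibitem[Be]{Be} P. Berger, {\em Typicality of $C^\infty$-maps displaying a fast growth of the number of
periodic points}, arXiv:2612.43783.

\bibitem[BB]{BB} M. Boyle, J. Buzzi, {\em The almost Borel structure of surface diffeomorphisms, Markov
shifts and their factors}, J. Eur. Math. Soc. 19 (2017).

\bibitem[Bu08]{Bu08} D. Burguet, {\em A proof of Yomdin--Gromov's algebraic lemma}, Israel J. Math. 168
(2008).

\bibitem[Bu20]{Bu20} D. Burguet, {\em Periodic expansiveness of smooth surface diffeomorphisms and
applications}, J. Eur. Math. Soc. 22 (2020).

\bibitem[Bz]{Bz} J. Buzzi, {\em The degree of Bowen factors and injective codings of diffeomorphisms},
J. Mod. Dyn. 16 (2020).

\bibitem[BCLLY]{BCLLY} J. Buzzi, S. Crovisier, Y. Lima, C. Luo, D. Yang, {\em Symbolic dynamics for
non-uniformly hyperbolic flows}, arXiv:2608.14095.

\bibitem[BCS22]{BCS22} J. Buzzi, S. Crovisier, O. Sarig, {\em Continuity properties of Lyapunov exponents for
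surface diffeomorphisms}, Invent. Math. 230 (2022).

\bibitem[BCS25]{BCS25} J. Buzzi, S. Crovisier, O. Sarig, {\em Strong positive recurrence and exponential
mixing for diffeomorphisms}, preprint (2025).

\bibitem[BS]{BS} J. Buzzi, O. Sarig, {\em Uniqueness of equilibrium measures for countable Markov shifts and
multidimensional piecewise expanding maps}, Ergodic Theory Dynam. Systems 23 (2003).

\bibitem[CKW]{CKW} V. Climenhaga, G. Knieper, K. War, {\em Closed geodesics on surfaces without conjugate
points}, Commun. Contemp. Math. 24 (2022).

\bibitem[Gr]{Gr} M. Gromov, {\em Entropy, homology and semialgebraic geometry}, Ast\'erisque 145--146 (1987).

\bibitem[HSY]{HSY} B. Hunt, T. Sauer, J. Yorke, {\em Prevalence: a translation-invariant ``almost every'' on
infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem[Ka]{Ka} V. Kaloshin, {\em Generic diffeomorphisms with superexponential growth of number of periodic
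orbits}, Comm. Math. Phys. 211 (2000).

\bibitem[KH]{KH} V. Kaloshin, B. Hunt, {\em Stretched exponential estimates on growth of the number of
periodic points for prevalent diffeomorphisms I}, Ann. of Math. 165 (2007).

\bibitem[Kat]{Kat} A. Katok, {\em Lyapunov exponents, entropy and periodic orbits for diffeomorphisms},
Publ. Math. IH\'ES 51 (1980).

\bibitem[Ko]{Ko} H. Komatsu, {\em The implicit function theorem for ultradifferentiable mappings}, and
{\em Ultradifferentiability of solutions of ordinary differential equations}, Proc. Japan Acad. Ser. A 55
(1979) and 56 (1980).

\bibitem[LLS]{LLS} F. Ledrappier, Y. Lima, O. Sarig, {\em Ergodic properties of equilibrium measures for
smooth three dimensional flows}, Comment. Math. Helv. 91 (2016).

\bibitem[LL]{LL} M. Li, X. Liu, {\em Thermodynamic formalism for singular flows}, arXiv:2604.26936.

\bibitem[LT1]{LT1} G. Liao, Y. Tong, {\em A prime orbit theorem for smooth surface diffeomorphisms},
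arXiv:2608.10971.

\bibitem[LT2]{LT2} G. Liao, Y. Tong, {\em Periodic orbit asymptotics and dynamical zeta functions for smooth
surface diffeomorphisms}, arXiv:2611.30294.

\bibitem[LS]{LS} Y. Lima, O. Sarig, {\em Symbolic dynamics for three dimensional flows with positive
topological entropy}, J. Eur. Math. Soc. 21 (2019). Numbering as in arXiv:1408.3427, version of October 2016.

\bibitem[Ma]{Ma} G. Margulis, {\em Certain applications of ergodic theory to the investigation of manifolds
of negative curvature}, Funkcional. Anal. i Prilo\v zen. 3 (1969).

\bibitem[PP]{PP} W. Parry, M. Pollicott, {\em An analogue of the prime number theorem for closed orbits of
Axiom A flows}, Ann. of Math. 118 (1983).

\bibitem[Ri]{Ri} R. Ricks, {\em Counting closed geodesics in a compact rank-one locally CAT(0) space},
Ergodic Theory Dynam. Systems 42 (2022).

\bibitem[VF]{VF} {\em An Artin--Mazur theorem for vector fields}, arXiv:2612.43766.

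\bibitem[Y83]{Y83} Y. Yomdin, {\em The geometry of critical and near-critical values of differentiable
mappings}, Math. Ann. 264 (1983).

\bibitem[Y85]{Y85} Y. Yomdin, {\em A quantitative version of the Kupka--Smale theorem}, Ergodic Theory Dynam.
Systems 5 (1985).

\bibitem[Y87]{Y87} Y. Yomdin, {\em Volume growth and entropy}, Israel J. Math. 57 (1987).

\bibitem[Za]{Za} Y. Zang, {\em Measures of maximal entropy for $C^\infty$ three-dimensional flows},
arXiv:2503.21183.

\end{thebibliography}

\end{document}
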